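\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage{hyperref,fullpage}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\adw}{\mathrm{adw}}
\newcommand{\subw}{\mathrm{subw}}
\newcommand{\fhw}{\mathrm{fhw}}
\newcommand{\tin}{\mathsf{tree}\textnormal{-}\alpha}
\newcommand{\atin}{\mathsf{ad}\textnormal{-}\alpha}
\newcommand{\STAB}{\mathrm{STAB}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Bd}{\mathsf{Bd}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cmsotwo}{\ensuremath{\mathsf{CMSO}_2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
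\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Tree decompositions with bounded adaptive width:\\
independent sets and constraint satisfaction in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph has small tree-independence number if some tree decomposition has bags that are light with respect to every distribution on independent sets.
We show that its main algorithmic consequences survive when the quantifiers are exchanged, so that the decomposition may depend on the distribution.
For hypergraphs, the same exchange leads from fractional hypertree width to adaptive width, which is bounded exactly when submodular width is bounded.
Marx [J.~ACM, 2013] proved that constraint satisfaction is fixed-parameter tractable on such hypergraphs, and left open whether it is solvable in polynomial time.
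We prove that it is: an instance $\II$ of adaptive width at most $k$ can be solved deterministically in time $|\II|^{\Oh(k\log k)}$.
With Marx's lower bound, this determines, under the Exponential Time Hypothesis, all recursively enumerable hypergraph classes on which constraint satisfaction is solvable in polynomial time.
For graphs, we obtain polynomial-time algorithms for Max Weight Independent Set, for packing subgraphs at even distance, and for finding large sparse induced subgraphs with a fixed \cmsotwo{} property.
They apply, in particular, to every class that is closed under adding true twins and has treewidth at most linear in the clique number.
\end{abstract}

\section{Introduction}\label{sec:intro}

Dynamic programming along a tree decomposition is efficient as long as a solution can behave in only polynomially many ways on each bag.
The bags themselves may be large.
For problems on independent sets, this leads to the \emph{tree-independence number} $\tin(G)$ of Yolov~\cite{Yolov} and of Dallard, Milani\v{c}, and \v{S}torgel~\cite{DMS}.
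Milani\v{c} and Rz\k{a}\.zewski~\cite{MR} showed that, when this parameter is bounded, one can pack subgraphs at any even distance and find a heaviest induced subgraph of bounded chromatic number with a fixed \cmsotwo{} property in polynomial time.
The decomposition they need can be computed by~\cite{DFGKM}.

The question behind this work is whether such problems are tractable in \emph{$(\tw,\omega)$-bounded} classes, where the treewidth of every induced subgraph is bounded by a function of its clique number.
Such a class has bounded tree-independence number if it is defined by finitely many forbidden induced subgraphs~\cite{HS}, but not in general~\cite{CT}.
If the bounding function is a polynomial, the tree-independence number is polylogarithmic~\cite{CEL}, which yields quasipolynomial-time algorithms~\cite{LPR}.

An older problem of the same kind concerns the \emph{constraint satisfaction problem} (CSP), or equivalently the evaluation of Boolean conjunctive queries.
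For a class $\HH$ of hypergraphs, let $\mathrm{CSP}(\HH)$ be the restriction of CSP to instances whose constraint scopes form a hypergraph in $\HH$.
For which $\HH$ is this problem solvable in polynomial time?
For bounded arity the answer is bounded treewidth, under a standard complexity assumption~\cite{Grohe}.
For unbounded arity, polynomial-time algorithms were found for bounded hypertree width~\cite{GLS02} and then for bounded \emph{fractional hypertree width}~\cite{GM,MarxApprox}, the hypergraph counterpart of the tree-independence number.
To our knowledge, this has remained the most general sufficient condition.

Marx~\cite{MarxTT,MarxSub} discovered that one gains by letting the decomposition depend on the instance.
He introduced \emph{adaptive width} and \emph{submodular width}, and proved that they are bounded on the same classes, some of which have unbounded fractional hypertree width.
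He also proved the following dichotomy, where the parameter is the hypergraph of the instance.

\begin{theorem}[Marx~\cite{MarxSub}]\label{thm:marx}
Let $\HH$ be a recursively enumerable class of hypergraphs.
If $\HH$ has bounded submodular width, then $\mathrm{CSP}(\HH)$ is fixed-parameter tractable.
Otherwise it is not, unless the Exponential Time Hypothesis (ETH) fails.
\end{theorem}

The running time of his algorithm is doubly exponential in the number of variables.
The later algorithms in~\cite{PANDA,PANDAX} improve the dependence on the size of the relations, but also treat the hypergraph as a parameter.
Marx left open whether these classes admit polynomial-time algorithms.

\subsection{Our results and relation to previous work}

Our main result answers this question.
All definitions are given in Section~\ref{sec:prelim}. Throughout, $k\ge2$ is an integer.

\begin{theorem}\label{thm:csp}
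There is a deterministic algorithm that, given $k$ and a CSP instance $\II$ whose hypergraph has adaptive width at most $k$, finds a solution of minimum cost, or concludes that there is no solution, in time $|\II|^{\Oh(k\log k)}$.
\end{theorem}

No decomposition is needed in the input.
Since adaptive width is at most submodular width, Theorems~\ref{thm:marx} and~\ref{thm:csp} give the classification.

\begin{corollary}\label{cor:dichotomy}
Assume the ETH. For a recursively enumerable class $\HH$ of hypergraphs, the following are equivalent:
\begin{enumerate}[nosep]
\item $\mathrm{CSP}(\HH)$ is solvable in polynomial time;
\item $\mathrm{CSP}(\HH)$ is fixed-parameter tractable;
\item $\HH$ has bounded submodular width.
\end{enumerate}
\end{corollary}

Our proof also shows that adaptive width at most $k$ implies submodular width $\Oh(k\log k)$ (Corollary~\ref{cor:subw}); the bound in~\cite{MarxSub} is $\Oh(k^4)$.

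\medskip
We turn to graphs.
The \emph{adaptive tree-independence number} $\atin(G)$ is the least number $c$ such that, for every random independent set $I$ of $G$, some tree decomposition satisfies $\mathbb{E}\,|I\cap X|\le c$ for all its bags $X$.
The decomposition depends on the distribution of $I$, but not on the outcome.
Clearly $\atin(G)\le\tin(G)$.
Both main algorithmic results of~\cite{MR} extend to the smaller parameter.

\begin{theorem}\label{thm:graphs}
For every fixed $k$, the following problems can be solved in polynomial time in graphs $G$ with $\atin(G)\le k$.
\begin{enumerate}[label=(\alph*),nosep]
\item \textsc{Max Weight Independent Set}.
\item Given an even integer $d\ge2$ and a list of weighted connected non-null subgraphs of $G$, find a heaviest sublist whose members are at pairwise distance at least $d$.
\item For a fixed integer $r$ and a fixed \cmsotwo{} sentence $\psi$, find a heaviest set $F\subseteq V(G)$ with $\chi(G[F])\le r$ and $G[F]\models\psi$, or conclude that there is none.
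\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:twins}
Let $\mathcal{G}$ be a graph class closed under adding true twins, and suppose that $\tw(G)\le c\cdot\omega(G)$ for some constant $c$ and all $G\in\mathcal{G}$.
Then the problems of Theorem~\ref{thm:graphs} can be solved in polynomial time in $\mathcal{G}$.
\end{corollary}

Such classes can have unbounded tree-independence number, and even unbounded induced matching treewidth (Remark~\ref{rem:example}).
We do not settle the case of arbitrary $(\tw,\omega)$-bounded classes, and our algorithms do not count solutions.

\medskip
Let us describe the method.
We replace a separator by a \emph{sweep}, a one-parameter family of separators such that each solution is simple on most of them.
A direct recursion would guess one separator at each of $\Theta(\log n)$ levels and remember all the guesses, which takes quasipolynomial time.
We instead let the region of a subproblem \emph{grow} across its old boundaries at each step, by geometrically decreasing amounts.
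The two child regions then cover the parent region whatever the guesses were, so earlier guesses can be forgotten.
The resulting structure, a \emph{sweep tree}, is the first new ingredient.
The second is an algorithm that finds a balanced sweep whose cost does not depend on $n$.
It starts from a trivial separation routine and repeatedly turns the current routine into one of half the cost.

Several of our tools come from earlier work.
Fractional separators measured by edge covers are central in~\cite{MarxSub,KLSSX,CEL}.
We use the metric relaxation and the ball growing of Leighton and Rao~\cite{LR}, and we alternate between splitting a region and splitting its boundary, as is customary in treewidth approximation.
The grouping by scales in Lemma~\ref{lem:list} adapts Marx's rounding of fractional separators~\cite{MarxSub}.
Keeping only the likely partial assignments is in the spirit of~\cite{PANDAX}.
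Our tables keep lexicographically best partial solutions, as in~\cite{ACPRS}, and Theorem~\ref{thm:graphtree} uses iterative compression~\cite{RSV}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} sets up a common language for graphs and hypergraphs.
Sweep trees are defined and constructed in Section~\ref{sec:sweeps}.
We apply them to constraint satisfaction in Section~\ref{sec:csp} and to graph problems in Section~\ref{sec:graphs}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$.
We write $G=(V,E)$ and $n=|V|\ge1$.
Two vertex sets \emph{touch} if they intersect or are joined by an edge.
For $x\in\R^V$ and $S\subseteq V$, let $x(S)=\sum_{v\in S}x(v)$, and let $x\one_S$ be the vector that equals $x$ on $S$ and $0$ elsewhere.
For $y\in\R_{\ge0}^V$, let $\dist_y(u,v)$ be the minimum of $y(V(Q))$ over all $u$-$v$-paths $Q$, or $\infty$ if there is none.
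Both ends are counted, so $\dist_y(v,v)=y(v)$.
The triangle inequality holds, and every finite distance is attained by an induced path.

\paragraph{Hypergraphs and constraint satisfaction.}
In our hypergraphs all edges are nonempty and every vertex lies in an edge.
Two vertices are adjacent in the \emph{primal graph} of $H$ if they lie in a common edge.
Paths and tree decompositions of $H$ are those of its primal graph.

A \emph{CSP instance} $\II$ consists of a set $V$ of variables, a finite domain, and a list of constraints.
A constraint has a \emph{scope} $e\subseteq V$ and an explicit list $R_e$ of allowed assignments to $e$, each with a rational cost.
A \emph{solution} is an assignment to $V$ whose restriction to each scope $e$ lies in $R_e$.
Its cost is the sum of the costs of these restrictions.
The hypergraph of $\II$ has vertex set $V$ and one edge for each constraint, namely its scope.
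The encoding length of $\II$ is denoted by $|\II|$.

\paragraph{Two polytopes.}
We work with a pair $(G,P)$ of one of two kinds:
\begin{itemize}[nosep]
\item $G$ is a graph and $P=\STAB(G)$ is the convex hull of the indicator vectors of its independent sets;
\item $G$ is the primal graph of a hypergraph $H$, and $P=\FI(H)$ consists of all $x\in\R^V_{\ge0}$ with $x(e)\le1$ for every edge $e$ of $H$.
\end{itemize}
For $y\in\R_{\ge0}^V$, put $\|y\|=\max_{x\in P}\langle x,y\rangle$.
This function is monotone, subadditive, and positively homogeneous. Moreover,
\begin{align}
y(I)\le\|y\|&\le y(V) &&\text{for every independent set $I$ of $G$,}\label{eq:N1}\\
\|y\one_S\|+\|y\one_{S'}\|&\le\|y\| &&\text{whenever $S$ and $S'$ do not touch.}\label{eq:N2}
\end{align}
Indeed, $\STAB(G)\subseteq P\subseteq[0,1]^V$ gives~\eqref{eq:N1}.
For~\eqref{eq:N2}, note that $x\one_S+x'\one_{S'}\in P$ for all $x,x'\in P$.
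An \emph{oracle for $P$} takes a rational vector $y\ge0$ and returns a vertex $x$ of $P$ with $\langle x,y\rangle=\|y\|$.
For $\FI(H)$, linear programming provides such an oracle.

\paragraph{Width parameters.}
The \emph{width} of $(G,P)$ is
\[
\max_{x\in P}\ \min_{(T,\{X_t\})}\ \max_{t\in V(T)}x(X_t),
\]
where the minimum is over the tree decompositions of $G$.
For $P=\STAB(G)$ this is $\atin(G)$, and for $P=\FI(H)$ it is the \emph{adaptive width} $\adw(H)$.
Exchanging the first maximum with the minimum gives $\tin(G)$ and the \emph{fractional hypertree width} $\fhw(H)$, respectively.
The \emph{submodular width} $\subw(H)$ is obtained by letting $x$ range over all monotone submodular functions on $2^V$ that vanish on $\emptyset$ and are at most $1$ on every edge.
We have $\adw(H)\le\subw(H)\le\fhw(H)$~\cite{MarxSub}.

\section{Sweep trees}\label{sec:sweeps}

A \emph{sweep} of $G$ is a family $J=(J_v)_{v\in V}$ of nonempty closed subintervals of $[0,1]$ such that $J_u\cap J_v\neq\emptyset$ for every edge $uv$.
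Its \emph{cost} is $\|(|J_v|)_{v\in V}\|$, where $|J_v|$ is the length of $J_v$.
For a \emph{threshold} $\theta\in(0,1)$, define the \emph{interior} and the \emph{boundary} by
\[
\In_J(\theta)=\{v:\max J_v<\theta\},\qquad \Bd_J(\theta)=\{v:\theta\in J_v\}.
\]

A \emph{sweep tree} of $G$ is a rooted tree in which every node $t$ has at most two children and carries a sweep $J^t$, subject to two conditions.
\begin{enumerate}[label=(S\arabic*),nosep]
\item If $t$ is the root, then $J^t_v=\{0\}$ for all $v\in V$.
\item If $1\notin J^t_v$, then $t$ has a child $t'$ with $0\in J^{t'}_v$.
\end{enumerate}
Its \emph{cost} is the largest cost of its sweeps.
We write $\In_t$ and $\Bd_t$ for $\In_{J^t}$ and $\Bd_{J^t}$, and put $Z_t=\{v:0\in J^t_v\}$.
The following is immediate from the definitions.

\begin{observation}\label{obs}
For every node $t$ of a sweep tree and every threshold $\theta$:
\begin{enumerate}[label=(\roman*),nosep]
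\item $\In_t(\theta)\cup\Bd_t(\theta)$ contains $Z_t$ and all neighbors of vertices in $\In_t(\theta)$;
\item $\In_t(\theta)$ is contained in the union of the sets $Z_{t'}$ over the children $t'$ of $t$.
\end{enumerate}
\end{observation}

The aim of this section is the following theorem.
The degree of the polynomial in it does not depend on $k$.

\begin{theorem}\label{thm:tree}
Given $k$ and $(G,P)$ with an oracle for $P$, one can in polynomial time either conclude that $(G,P)$ has width greater than $k$, or compute a sweep tree with $\Oh(n^8)$ nodes and cost $\Oh(k\log k)$.
\end{theorem}

\subsection{Balanced separations}

A \emph{separation} is a triple $(A,B,y)$, with $A,B\subseteq V$ and $y\in\R_{\ge0}^V$, such that $\dist_y(a,b)\ge1$ for all $a\in A$ and $b\in B$.
The sets $A$ and $B$ may intersect.
The \emph{cost} of the separation is $\|y\|$.
It is \emph{$\beta$-balanced} for a probability distribution $\pi$ on $V$ if $\pi(A)\ge\beta$ and $\pi(B)\ge\beta$.
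A \emph{$(\beta,\kappa)$-routine} is an algorithm that, given a rational $\pi$, either returns a $\beta$-balanced separation of cost at most $\kappa$ or correctly reports that the width of $(G,P)$ exceeds $k$.
Such a report ends the whole computation, so we will ignore this outcome when calling a routine.

The width is used only in the next lemma.

\begin{lemma}\label{lem:lp}
Given a rational distribution $\pi$, one can in polynomial time either conclude that the width exceeds $k$, or find $y\ge0$ with $\|y\|\le k$ and
\begin{equation}\label{eq:spread}
\sum_{u,v\in V}\pi(u)\pi(v)\min\{1,\dist_y(u,v)\}\ge\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
Call $Z\subseteq V$ \emph{central} if $\pi(C)\le1/2$ for every component $C$ of $G-Z$.
Then $y=\one_Z$ satisfies~\eqref{eq:spread}, since $\sum_C\pi(C)^2\le1/2$.
It is standard that every tree decomposition has a central bag.
So if the width is at most $k$, then for every $x\in P$ there is a central set $Z$ with $x(Z)\le k$.
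By the minimax theorem, some convex combination $y$ of indicator vectors of central sets has $\|y\|\le k$.
It satisfies~\eqref{eq:spread}, as the left-hand side is concave in $y$.

To find such a vector, consider variables $y(v),d_{uv}\in[0,1]$ and the constraints
\[
d_{uu}\le y(u),\qquad d_{uw}\le d_{uv}+y(w)\ \text{ for adjacent } v,w,\qquad \sum_{u,v}\pi(u)\pi(v)d_{uv}\ge\tfrac12,
\]
together with $\langle x,y\rangle\le k$ for all vertices $x$ of $P$.
For a given $y$, the largest values of $d_{uv}$ allowed by the first two families are $\min\{1,\dist_y(u,v)\}$.
The oracle separates over the last family.
Hence the ellipsoid method~\cite{GLS} finds a feasible point, or proves that there is none, in polynomial time.
\end{proof}

We now show how to lower the cost of a routine at the price of a worse balance.

\begin{lemma}\label{lem:cheaper}
Let $\kappa\ge2$ be an integer.
From a $(1/6,\kappa)$-routine one obtains a $(1/24,\Oh(k\log\kappa))$-routine.
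It calls the former at most once, on its input distribution conditioned on a subset of $V$, and otherwise takes polynomial time.
\end{lemma}

\begin{proof}
Set
\[
m=4\kappa+1,\qquad \delta=\frac1{48m},\qquad h=\lceil\log(1/\delta)\rceil+1,\qquad \rho=\frac1{16h}.
\]
Given $\pi$, compute $y$ by Lemma~\ref{lem:lp}, and let $\Ball(v,r)=\{u:\dist_y(v,u)\le r\}$.
We will find two sets of $\pi$-measure at least $1/24$ whose $\dist_y$-distance is at least $\rho/2$.
Together with $2y/\rho$, they form a separation of cost at most $32hk=\Oh(k\log\kappa)$.

Any two vertices of a ball of radius $1/8$ are at distance at most $1/4$.
So if such a ball has measure $p$, then~\eqref{eq:spread} gives $1-\frac34p^2\ge\frac12$, and hence $p<5/6$.
If $\pi(\Ball(v,1/16))\ge1/12$ for some $v$, we can therefore return $\Ball(v,1/16)$ and $V\setminus\Ball(v,1/8)$.
Assume from now on that all balls of radius $1/16$ have measure less than $1/12$.

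Start with $L=V$.
While there is $v\in V$ with $\pi(L\cap\Ball(v,\rho))\ge\delta$, take the least $j\ge1$ such that
\[
\pi\bigl(L\cap\Ball(v,(j+1)\rho)\bigr)\le2\,\pi\bigl(L\cap\Ball(v,j\rho)\bigr).
\]
As $2^h\delta>1$, we have $j\le h$.
Call $L\cap\Ball(v,j\rho)$ a \emph{core}, and delete $\Ball(v,(j+1)\rho)$ from $L$.
When the process stops, every core has measure less than $1/12$, distinct cores are at distance greater than $\rho$, and the cores have total measure at least $(1-\pi(L))/2$.

If $\pi(L)\le1/2$, the cores have total measure at least $1/4$.
Collect cores until their measure first reaches $1/12$.
It is then below $1/6$, so the remaining cores have measure at least $1/12$ as well, and we return the two unions.

Suppose that $\pi(L)>1/2$, and let $\pi'$ be $\pi$ conditioned on $L$. Then
\begin{equation}\label{eq:light}
\pi'(\Ball(v,\rho))<2\delta\qquad\text{for all }v\in V.
\end{equation}
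The given routine, applied to $\pi'$, returns a separation $(A,B,y')$ with $\|y'\|\le\kappa$.
Form a bipartite graph $\Gamma$ on disjoint copies of $A$ and $B$ by joining $a\in A$ and $b\in B$ when $\dist_y(a,b)\le\rho/2$.
Note that this distance is measured with $y$, not with $y'$.
Compute a vertex cover of $\Gamma$ of minimum $\pi'$-weight.
If its weight is at most $1/12$, delete it.
What is left of $A$ and $B$ are sets of $\pi'$-measure at least $1/12$, and thus of $\pi$-measure at least $1/24$, at distance greater than $\rho/2$. We return them.

It remains to show that the weight cannot exceed $1/12$. Suppose that it does.
By the weighted K\H{o}nig theorem, the edges of $\Gamma$ have nonnegative weights with sum greater than $1/12$ such that the weight at each vertex $v$ is at most $\pi'(v)$.
Normalizing, we get a distribution on the edges $ab$ of $\Gamma$ in which each $a\in A$ occurs with probability at most $12\pi'(a)$.
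For each edge $ab$, fix an induced $a$-$b$-path in $G$ of $y$-weight at most $\rho/2$.

Draw $m$ edges independently.
If the paths of $ab$ and $a'b'$ touch, then $a'\in\Ball(a,\rho)$.
By~\eqref{eq:light}, for two given draws this has probability at most $24\delta=1/(2m)$.
So each drawn path touches none of the others with probability at least $1/2$.
Hence $G$ contains at least $m/2$ induced $A$-$B$-paths, no two of which touch.
Each has $y'$-weight at least $1$, and their union induces a bipartite graph.
Thus some independent set has $y'$-weight at least $m/4>\kappa$, contrary to~\eqref{eq:N1}.
\end{proof}

The balance can be restored at the price of a constant factor in the cost.

\begin{lemma}\label{lem:balance}
From a $(1/24,\kappa)$-routine one obtains a $(1/6,20\kappa)$-routine.
It calls the former at most five times, on its input distribution conditioned on subsets of $V$, and otherwise takes polynomial time.
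\end{lemma}

\begin{proof}
Given $\pi$, start with $W=\emptyset$, and perform rounds $i=1,2,\ldots$ while $\pi(W)<1/6$.
In round $i$, apply the given routine to $\pi$ conditioned on $V\setminus W$.
Let $(A_i,B_i,y_i)$ be the result, with $W$ removed from both sets.
Both sets have $\pi$-measure at least $\frac1{24}\cdot\frac56=\frac5{144}$.

Let $A_i^+=\{v:\dist_{y_i}(A_i,v)<1/2\}$, and define $B_i^+$ similarly.
These sets are disjoint, so by symmetry we may assume $\pi(A_i^+)\le1/2$.
Let $C_i=\{v:\dist_{y_i}(A_i,v)<1/4\}$.
If $\pi(C_i)\ge1/6$, return $(C_i,V\setminus A_i^+,4y_i)$, which is a $1/6$-balanced separation by the triangle inequality.
Otherwise add $A_i$ to $W$.

If nothing has been returned, then $\pi(W)\ge1/6$ after at most five rounds, since $25/144>1/6$.
Return $\bigl(W,\,V\setminus\bigcup_iC_i,\,4\sum_iy_i\bigr)$.
This is a separation of cost at most $20\kappa$, and its second set has measure greater than $1-5/6$.
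\end{proof}

\begin{theorem}\label{thm:sep}
There is a polynomial-time $(1/6,\kappa)$-routine with $\kappa=\Oh(k\log k)$.
Moreover, the vectors $y$ that it returns have all entries in $\{0,\frac1n,\frac2n,\ldots,1\}$.
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:cheaper} and~\ref{lem:balance} turn a $(1/6,\kappa)$-routine into a $(1/6,Ck\log\kappa)$-routine, for an absolute constant $C$.
Choose an integer $\kappa_0=\Oh(k\log k)$, with $\kappa_0\ge2$, such that $Ck\log\kappa\le\kappa/2$ for all $\kappa\ge\kappa_0$.
Always returning $(V,V,\one_V)$ is a $(1/6,2^{\lceil\log n\rceil}\kappa_0)$-routine, by~\eqref{eq:N1}.
Applying the transformation $\lceil\log n\rceil$ times gives a $(1/6,\kappa_0)$-routine.
It makes $\Oh(5^{\log n})=\Oh(n^3)$ recursive calls.
Each of them receives the original distribution conditioned on a subset of $V$, so all numbers have polynomial size.

Finally, round the entries of $y$ up to multiples of $1/n$ and cap them at $1$.
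The result is still a separation, and by~\eqref{eq:N1} the cost grows by at most $1$.
\end{proof}

\begin{corollary}\label{cor:sweep}
Let $\kappa$ be as in Theorem~\ref{thm:sep}.
Given a rational distribution $\pi$, one can in polynomial time either conclude that the width exceeds $k$, or find a sweep $I$ of cost at most $\kappa$, whose endpoints are multiples of $1/n$, such that $\pi(\{v:0\in I_v\})\ge1/6$ and $\pi(\{v:1\in I_v\})\ge1/6$.
\end{corollary}

\begin{proof}
Take $(A,B,y)$ from Theorem~\ref{thm:sep}, let $d(v)=\dist_y(A,v)$, and put
\[
I_v=\bigl[\min\{1,d(v)-y(v)\},\ \min\{1,d(v)\}\bigr].
\]
For an edge $uv$ we have $d(v)-y(v)\le d(u)$ and $d(u)-y(u)\le d(v)$, so $I_u$ meets $I_v$.
Also $|I_v|\le y(v)$ for all $v$, while $0\in I_v$ for $v\in A$ and $1\in I_v$ for $v\in B$.
\end{proof}

\subsection{Constructing a sweep tree}

Each node will first receive an auxiliary sweep $D$, of which only the window $[0,1/24]$ is used for the sweep tree.
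In passing to a child we collapse this window to the point $0$, which is what ensures~(S2).
The collapse stretches the rest of $D$ by a factor of $24/23$, and balanced splitting will pay for the stretch.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Define nondecreasing maps $f,g\colon[0,1]\to[0,1]$ by
\[
f(z)=\max\Bigl\{0,\frac{24z-1}{23}\Bigr\},\qquad g(z)=\min\{1,\max\{0,6z-3\}\}.
\]
Thus $f=0$ on $[0,1/24]$ and $f(1)=1$, while $g=0$ on $[0,1/2]$ and $g=1$ on $[2/3,1]$.
For sweeps $D$ and $I$, with $D_v=[a,b]$ and $I_v=[a',b']$, define
\[
(D*I)_v=
\begin{cases}
[0,1] & \text{if }|I_v|\ge1/6,\\
\bigl[\max\{f(a),g(a')\},\ \max\{f(b),g(b')\}\bigr] & \text{otherwise.}
\end{cases}
\]
This is a sweep: if $z\in D_u\cap D_v$ and $z'\in I_u\cap I_v$, then $\max\{f(z),g(z')\}$ lies in both $(D*I)_u$ and $(D*I)_v$.
Let $\bar I$ be the reflection of $I$ under $z\mapsto1-z$.
If $I$ satisfies the conclusion of Corollary~\ref{cor:sweep}, then so does $\bar I$.

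\paragraph*{The construction.}
We build a tree with sweeps $D^t$ from the top down.
At the root, which has depth $0$, all intervals are $\{0\}$.
For a node $t$, let
\[
U_t=\{v:1\notin D_v^t\},\qquad y_t(v)=|D_v^t|,\qquad c_t=\|y_t\|.
\]
If $U_t=\emptyset$, then $t$ is a leaf. Otherwise we choose a distribution $\pi$.
If $t$ has even depth and $c_t>0$, we get $x\in P$ with $\langle x,y_t\rangle=c_t$ from the oracle and set $\pi(v)=x(v)y_t(v)/c_t$.
In all other cases $\pi$ is uniform on $U_t$.
Let $I$ be the sweep given by Corollary~\ref{cor:sweep} for $\pi$.
The node $t$ gets two children, with the sweeps $D^t*I$ and $D^t*\bar I$.
By symmetry, it suffices to analyze the child $t'$ with $D^{t'}=D^t*I$.

\paragraph*{The size.}
Since $f(1)=g(1)=1$, we have $U_{t'}\subseteq U_t\setminus\{v:1\in I_v\}$.
So $|U_{t'}|\le\frac56|U_t|$ if $t$ has odd depth.
The depth of the tree is therefore at most $2\log n/\log(6/5)+2$, and the tree has $\Oh(n^8)$ nodes.
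All endpoints at depth $i$ are multiples of $1/(23^in)$.
Hence the construction takes polynomial time.

\paragraph*{The cost.}
Let $S=\{v:|I_v|<1/6\text{ and }\min I_v<2/3\}$. We claim that
\[
y_{t'}(v)\le\tfrac{24}{23}\,y_t(v)\one_S(v)+6|I_v|\qquad\text{for all }v\in V.
\]
If $|I_v|\ge1/6$, the right-hand side is at least $1$.
If $v\in S$, use that $f$ and $g$ have Lipschitz constants $24/23$ and $6$.
In the remaining case $D^{t'}_v=\{1\}$.
This proves the claim, and consequently
\begin{equation}\label{eq:step}
c_{t'}\le\tfrac{24}{23}\,\|y_t\one_S\|+6\kappa\le\tfrac{24}{23}\,c_t+6\kappa .
\end{equation}

Suppose now that $t$ has even depth and $c_t>0$.
Let $S'=\{v:|I_v|<1/6\text{ and }1\in I_v\}$.
We have $I_v\subseteq[0,5/6)$ for $v\in S$ and $I_v\subseteq(5/6,1]$ for $v\in S'$, so $S$ and $S'$ do not touch.
By the choice of $\pi$, the vertices with $1\in I_v$ contribute at least $c_t/6$ to $\langle x,y_t\rangle$.
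Those with $|I_v|\ge1/6$ contribute at most $6\kappa$, because $y_t(v)\le1\le6|I_v|$ for them.
Thus $\|y_t\one_{S'}\|\ge c_t/6-6\kappa$, and~\eqref{eq:N2} gives $\|y_t\one_S\|\le\frac56c_t+6\kappa$.
By the first inequality in~\eqref{eq:step},
\begin{equation}\label{eq:even}
c_{t'}\le\tfrac{20}{23}\,c_t+13\kappa .
\end{equation}
By~\eqref{eq:step}, this also holds when $c_t=0$.

It follows by induction that $c_t\le230\kappa$ at even depth and $c_t\le213\kappa$ at odd depth.
Indeed, \eqref{eq:even} takes the first bound to the second.
Inequality~\eqref{eq:step} takes the second to the first, since $\frac{24}{23}\cdot213+6<230$.

\paragraph*{The sweep tree.}
Let $J^t_v$ be the image of $D_v^t$ under $z\mapsto\min\{1,24z\}$.
Then $J^t$ is a sweep of cost at most $24\cdot230\kappa=\Oh(k\log k)$, and~(S1) holds.
For~(S2), suppose that $1\notin J_v^t$.
Then $D_v^t\subseteq[0,1/24)$.
So $v\in U_t$, the node $t$ is not a leaf, and $f$ vanishes on $D_v^t$.
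One of $I_v$ and $\bar I_v$ has its left endpoint in $[0,1/2]$, where $g$ vanishes.
For the corresponding child $t'$ we get $0\in D_v^{t'}$, and hence $0\in J_v^{t'}$.
\end{proof}

\section{Constraint satisfaction}\label{sec:csp}

In this section $\II$ is a CSP instance with hypergraph $H$, the graph $G$ is the primal graph of $H$, and $P=\FI(H)$.
Let $N=\max\{2,\max_e|R_e|\}$.

\subsection{Listing assignments to the boundary}

Even for a sweep of small cost, the solutions may induce superpolynomially many assignments to a boundary.
We show that each solution nevertheless appears on a short list for \emph{some} threshold.

\begin{lemma}\label{lem:list}
Let $K$ be a positive integer and $J$ a sweep of cost at most $K$.
In time polynomial in $N^K$ and the size of the input, one can compute a set $\Lambda$ of at most $(4n+1)N^{8K}$ pairs $(\theta,\beta)$, where $\theta$ is a threshold and $\beta$ is an assignment to $\Bd_J(\theta)$, with the following property.
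For every solution $a$ of $\II$ there is $(\theta,\beta)\in\Lambda$ such that $a$ extends $\beta$.
\end{lemma}

\begin{proof}
By linear programming duality, we can compute weights $s_e\ge0$ on the edges of $H$ such that
\[
\sum_es_e\le K,\qquad s(v):=\sum_{e\ni v}s_e\ge|J_v|\quad\text{for all }v\in V .
\]
Let $V^+=\{v:|J_v|>0\}$.
The \emph{scale} of $v\in V^+$ is the number $\ell(v)\in\{1,\frac12,\frac14,\ldots\}$ with $|J_v|\le\ell(v)<2|J_v|$.
Note that $s(v)>\ell(v)/2$.
Let $\widehat J_v$ be $J_v$ extended by $\ell(v)$ on both sides, and let $W(\theta)=\{v\in V^+:\theta\in\widehat J_v\}$.

For each edge $e$ of $H$, the intervals $J_v$ with $v\in e$ pairwise intersect, so they have a common point $z_e$.
If $v\in e\cap W(\theta)$, then
\begin{equation}\label{eq:closure}
|\theta-z_e|\le2\ell(v),\quad\text{and}\quad u\in W(\theta)\text{ for all }u\in e\cap V^+\text{ with }\ell(u)>\ell(v).
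\end{equation}
The second assertion follows from the first, since $z_e\in J_u$ and $\ell(u)\ge2\ell(v)$.

Fix an ordering of $V^+$ by nonincreasing scale.
For a threshold $\theta$, consider the following experiment, which assigns values to the variables of $W(\theta)$ in this order.
To assign $v$, choose an edge $e\ni v$ with probability $s_e/s(v)$.
Then choose uniformly a member of $R_e$ that agrees with all the values assigned so far, and give $v$ its value in that member.
If there is no such member, the experiment fails.

Fix a solution $a$, and let $q(\theta)$ be the probability that the experiment produces $a|_{W(\theta)}$.
For $X\subseteq V$, let $N_e(X)$ be the number of members of $R_e$ that agree with $a$ on $e\cap X$.
This number lies between $1$ and $N$, and does not increase as $X$ grows.
For $v\in e\cap W(\theta)$, let $p_{e,v}=N_e(X\cup\{v\})/N_e(X)$, where $X$ is the set of predecessors of $v$ in $W(\theta)$.
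Then $q(\theta)=\prod_{v\in W(\theta)}\sum_{e\ni v}\frac{s_e}{s(v)}p_{e,v}$.
By concavity of the logarithm,
\begin{equation}\label{eq:jensen}
\log\frac1{q(\theta)}\ \le\ \sum_{v\in W(\theta)}\sum_{e\ni v}\frac{s_e}{s(v)}\log\frac1{p_{e,v}}\ \le\ \sum_es_e\sum_\ell\frac2\ell\sum_{\substack{v\in e\cap W(\theta)\\ \ell(v)=\ell}}\log\frac1{p_{e,v}} .
\end{equation}

Let $V_{>\ell}$ and $V_{\ge\ell}$ be the sets of variables in $V^+$ of scale greater than $\ell$ and at least $\ell$, respectively. Put
\[
\Delta_{e,\ell}=\log\frac{N_e(V_{>\ell})}{N_e(V_{\ge\ell})} .
\]
These numbers are nonnegative and independent of $\theta$, and $\sum_\ell\Delta_{e,\ell}\le\log N$.
Suppose that the innermost sum on the right of~\eqref{eq:jensen} is nonempty for some $e$ and $\ell$.
By~\eqref{eq:closure}, we have $|\theta-z_e|\le2\ell$, and the variables of $e$ assigned before the first variable in the sum are exactly those of $e\cap V_{>\ell}$.
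So the sum telescopes to
\[
\log\frac{N_e(V_{>\ell})}{N_e(V_{\ge\ell}\cap W(\theta))}\le\Delta_{e,\ell}.
\]
For $\theta$ uniform in $(0,1)$, the event $|\theta-z_e|\le2\ell$ has probability at most $4\ell$. Hence
\begin{equation}\label{eq:mean}
\mathbb{E}_\theta\log\frac1{q(\theta)}\ \le\ \sum_es_e\sum_\ell\frac2\ell\cdot4\ell\cdot\Delta_{e,\ell}\ \le\ 8K\log N .
\end{equation}

The endpoints of the intervals $J_v$ and $\widehat J_v$ cut $(0,1)$ into at most $4n+1$ open intervals, and $W(\theta)$ is constant on each of them.
Let $\Theta$ be the set of their midpoints.
For $\theta\in\Theta$ we have $\Bd_J(\theta)\subseteq W(\theta)$.
By~\eqref{eq:mean}, $q(\theta)\ge N^{-8K}$ for some $\theta\in\Theta$.

For each $\theta\in\Theta$, we list all assignments to $W(\theta)$ that the experiment produces with probability at least $N^{-8K}$.
Their restrictions to $\Bd_J(\theta)$, paired with $\theta$, form $\Lambda$.
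To compute the list, add one variable at a time, keeping only the partial assignments reached with probability at least $N^{-8K}$.
At each stage there are at most $N^{8K}$ of them, and each has at most $|\II|$ extensions of positive probability.
Nothing is lost, since extending an assignment cannot increase its probability.
\end{proof}

\subsection{Algorithmic and structural consequences}

The regions of two sibling nodes overlap, so arbitrary partial solutions for them need not fit together.
This does no harm, because the tables only have to preserve the restrictions of one canonical solution.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
By Theorem~\ref{thm:tree}, compute a sweep tree of cost at most $K$, for an integer $K=\Oh(k\log k)$.
For each node $t$, let $\Lambda_t$ be the set given by Lemma~\ref{lem:list} for $J^t$.
Fix linear orders on the variables and on the domain.

Going from the leaves to the root, we compute for each node $t$ a list $\LL_t$ of at most $|\Lambda_t|$ assignments to $Z_t$.
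Consider $(\theta,\beta)\in\Lambda_t$, and let $A=\In_t(\theta)$.
By Observation~\ref{obs}(i), every scope that meets $A$ is contained in $A\cup\Bd_t(\theta)$.
Call the constraints with such scopes \emph{relevant}.

For each way of choosing one member of $\LL_{t'}$ for every child $t'$ of $t$, form an assignment $\sigma$ to $A$: the value of $v$ is taken from the first child $t'$ with $v\in Z_{t'}$.
This is possible by Observation~\ref{obs}(ii).
At a leaf, $A$ is empty and we form the empty assignment.
Call $\sigma$ a \emph{candidate} if $\sigma\cup\beta$ satisfies all relevant constraints.
If there are candidates, select one that minimizes the total cost of the relevant constraints, and subject to this is lexicographically first.
Add the restriction of $\sigma\cup\beta$ to $Z_t$ to the list $\LL_t$.
This restriction is defined by Observation~\ref{obs}(i).

Suppose that $\II$ has a solution, and let $a$ be the lexicographically first solution of minimum cost.
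We show by induction that $a|_{Z_t}\in\LL_t$ for every $t$.
Choose $(\theta,\beta)\in\Lambda_t$ such that $a$ extends $\beta$, and let $A=\In_t(\theta)$.
By the induction hypothesis for the children, $a|_A$ is a candidate.
Let $\sigma$ be the selected candidate, and let $a'$ be $a$ with its values on $A$ replaced by $\sigma$.
Then $a'$ agrees with $\sigma\cup\beta$ on the relevant scopes and with $a$ on all other scopes, so it is a solution.
If $\sigma\ne a|_A$, then $a'$ is cheaper than $a$, or equally cheap and lexicographically earlier.
This contradicts the choice of $a$.
Hence $\sigma=a|_A$, and $a|_{Z_t}\in\LL_t$.

At the root, $A=Z_t=V$ by~(S1), so every member of the list is a solution.
We return a cheapest member, or report that there is no solution if the list is empty.
The tree has $\Oh(n^8)$ nodes.
At each of them we form at most $\bigl((4n+1)N^{8K}\bigr)^3$ assignments.
The running time is therefore $|\II|^{\Oh(K)}$.
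\end{proof}

Theorem~\ref{thm:sep} also sharpens the relation between Marx's two parameters.
For $x\in\FI(H)$ and $\lambda>0$, a set $W\subseteq V$ is \emph{$(x,\lambda)$-connected} if the following holds for all disjoint $A,B\subseteq W$.
Whenever the edges of $H$ have nonnegative weights such that every $A$-$B$-path meets edges of total weight at least $1$, the sum of all weights is at least $\lambda\min\{x(A),x(B)\}$.
Let $\mathrm{con}_\lambda(H)$ be the maximum of $x(W)$ over all such $x$ and $W$.
Marx~\cite[Section~5]{MarxSub} proved that $\subw(H)=\Oh(\mathrm{con}_\lambda(H)+1)$ for some absolute constant $\lambda>0$.

\begin{corollary}\label{cor:subw}
Every hypergraph of adaptive width at most $k$ has submodular width $\Oh(k\log k)$.
\end{corollary}

\begin{proof}
Let $W$ be $(x,\lambda)$-connected, with $x(W)>0$.
Apply Theorem~\ref{thm:sep} to a sufficiently close rational approximation of $x\one_W/x(W)$, and intersect both resulting sets with $W$.
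We get a separation $(A,B,y)$ of cost at most $\kappa$ with $A,B\subseteq W$ and $x(A),x(B)\ge x(W)/7$.
As $y\ge1$ on $A\cap B$, we have $x(A\cap B)\le\kappa$.
By duality there are edge weights $s_e\ge0$ of sum at most $\kappa$ with $\sum_{e\ni v}s_e\ge y(v)$ for all $v$.
The vertex set of an $A$-$B$-path contains an induced $A$-$B$-path, which has at most two vertices in each edge of $H$.
So every $A$-$B$-path meets edges of total weight at least $1$ under the weights $2s_e$.
Applying the definition to $A\setminus B$ and $B\setminus A$ gives $\lambda(x(W)/7-\kappa)\le2\kappa$.
Thus $\mathrm{con}_\lambda(H)=\Oh(\kappa)=\Oh(k\log k)$.
\end{proof}

\section{Independent sets, packings, and \texorpdfstring{\cmsotwo}{CMSO2}}\label{sec:graphs}

In this section $P=\STAB(G)$, and weights are nonnegative rationals.
We fix an ordering of $V$.
A vertex set is \emph{better} than another if it is heavier, or equally heavy with a lexicographically larger indicator vector.
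Adding to both sets a third set, disjoint from both, does not change the comparison.

\subsection{Independent sets and packings at even distance}

For a node $t$ of a sweep tree, the endpoints of $J^t$ cut $(0,1)$ into at most $2n+1$ open intervals.
Let $\Theta_t$ be the set of their midpoints.
Suppose that $J^t$ has cost at most $K$ and that $\chi(G[F])\le r$.
For uniform $\theta$, the expectation of $|F\cap\Bd_t(\theta)|$ is $\sum_{v\in F}|J_v^t|$, which is at most $rK$ by~\eqref{eq:N1}. Therefore
\begin{equation}\label{eq:few}
|F\cap\Bd_t(\theta)|\le rK\qquad\text{for some }\theta\in\Theta_t .
\end{equation}

\begin{lemma}\label{lem:mwis}
Given a weighted graph and a sweep tree of cost at most $K$, a heaviest independent set can be found in time $n^{\Oh(K)}$ times a polynomial in the size of the input.
\end{lemma}

\begin{proof}
We compute lists $\LL_t$ of subsets of $Z_t$ from the leaves up.
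Let $\theta\in\Theta_t$, and let $S\subseteq\Bd_t(\theta)$ with $|S|\le K$.
For each choice of sets $F_{t'}\in\LL_{t'}$, one for every child $t'$ of $t$, form
\begin{equation}\label{eq:cand}
C=S\cup\Bigl(\In_t(\theta)\cap\bigcup_{t'}F_{t'}\Bigr).
\end{equation}
If some of these sets are independent, select the best independent one and add its intersection with $Z_t$ to $\LL_t$.
Each list has $n^{\Oh(K+1)}$ members.

Let $F$ be the best independent set of $G$.
We claim that $F\cap Z_t\in\LL_t$ for every $t$.
Take $\theta$ from~\eqref{eq:few} with $r=1$, and let $A=\In_t(\theta)$ and $S=F\cap\Bd_t(\theta)$.
By induction and Observation~\ref{obs}(ii), the set $C^*=S\cup(F\cap A)$ is among the sets~\eqref{eq:cand}.
If the selected set $C$ were better than $C^*$, then $C\cup(F\setminus A)$ would be better than $F$.
It would also be independent, by Observation~\ref{obs}(i).
So $C=C^*$, and the claim follows because $C^*\cap Z_t=F\cap Z_t$.
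At the root all listed sets are independent, and we return the best one.
\end{proof}

To construct a sweep tree we need an oracle for $\STAB(G)$, that is, an algorithm for the problem we are trying to solve.
We break the circle by adding one vertex at a time.

\begin{theorem}\label{thm:graphtree}
Given $k$ and a graph $G$ with $\atin(G)\le k$, a sweep tree of $G$ with $\Oh(n^8)$ nodes and cost $\Oh(k\log k)$ can be computed in time $n^{\Oh(k\log k)}$.
\end{theorem}

\begin{proof}
Let $K=\Oh(k\log k)$ be the bound from Theorem~\ref{thm:tree}.
Let $G_i$ be the subgraph induced by the first $i$ vertices.
Restricting tree decompositions shows that $\atin(G_i)\le k$.
For $G_1$ the oracle is trivial.

Suppose that we have a sweep tree of $G_i$ of cost at most $K$.
Give the next vertex the interval $[0,1]$ at every node.
Then add a new root above the old one, with all intervals equal to $\{0\}$.
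This is a sweep tree of $G_{i+1}$ of cost at most $K+1$.
It does not depend on any weights, so Lemma~\ref{lem:mwis} turns it into an oracle for $\STAB(G_{i+1})$.
With this oracle, Theorem~\ref{thm:tree} computes from scratch a sweep tree of $G_{i+1}$ with $\Oh(n^8)$ nodes and cost at most $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}(a) and (b)]
Part~(a) follows from Theorem~\ref{thm:graphtree} and Lemma~\ref{lem:mwis}.

For~(b), let $H_1,\ldots,H_m$ be the given subgraphs.
Let $Q_j$ be the set of vertices at distance at most $(d-2)/2$ from $H_j$; this use of balls is as in~\cite{MR}.
Each $G[Q_j]$ is connected, and $H_i$ and $H_j$ are at distance less than $d$ exactly when $Q_i$ and $Q_j$ touch.
So we need a heaviest independent set in the graph $G'$ on $\{1,\ldots,m\}$ in which distinct $i,j$ are adjacent when $Q_i$ and $Q_j$ touch.

Take a sweep tree of $G$ of cost at most $K$ from Theorem~\ref{thm:graphtree}.
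At each node $t$, assign to $j$ the set $\bigcup_{v\in Q_j}J_v^t$, which is an interval because $G[Q_j]$ is connected.
These intervals form a sweep of $G'$, and~(S1) and~(S2) are inherited.
To bound the cost, choose an induced path in $G[Q_j]$ between two vertices whose intervals contain the two endpoints of the interval of $j$.
The intervals along this path cover the interval of $j$.
For an independent set of $G'$, no two of the chosen paths touch, so their union induces a bipartite graph.
By~\eqref{eq:N1}, the new sweep has cost at most $2K$.
We finish by applying Lemma~\ref{lem:mwis} to $G'$.
\end{proof}

\subsection{\texorpdfstring{\cmsotwo}{CMSO2}-definable induced subgraphs}

We use the standard theory of types; see~\cite{Courcelle} and~\cite[Proposition~8]{GLPPR}.
Fix a \cmsotwo{} sentence $\phi$ and an integer $\ell$.
Every graph with an ordered list of at most $\ell$ boundary vertices has one of finitely many \emph{types}.
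If two such graphs have the same type, and each is glued along its boundary to the same third graph, then either both results satisfy $\phi$ or neither does.
Graphs of treewidth below a fixed bound can be recognized, and their types computed, in polynomial time~\cite{Bodlaender,Courcelle}.

\begin{proof}[Proof of Theorem~\ref{thm:graphs}(c)]
Let $\phi$ be the conjunction of $\psi$ with a sentence expressing $r$-colorability.
Call $F$ \emph{feasible} if $G[F]\models\phi$.
For feasible $F$ we have $\frac1r\one_F\in\STAB(G)$.
So $G$ has a tree decomposition with at most $rk$ vertices of $F$ in each bag, and $\tw(G[F])<rk$.

Compute a sweep tree of cost at most an integer $K$ by Theorem~\ref{thm:graphtree}, and consider the types for $\phi$ and $\ell=rK$.
We run the algorithm of Lemma~\ref{lem:mwis} with two changes.
First, $S$ ranges over the subsets of $\Bd_t(\theta)$ of size at most $\ell$.
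Second, among the sets $C$ in~\eqref{eq:cand} with $\tw(G[C])<rk$, we select the best one for each type of $G[C]$ with boundary $S$.
The intersections of all selected sets with $Z_t$ go into $\LL_t$.
All this takes polynomial time.

Suppose that a feasible set exists, and let $F$ be the best one.
We again show that $F\cap Z_t\in\LL_t$.
Take $\theta$ from~\eqref{eq:few}, and let $A=\In_t(\theta)$, $S=F\cap\Bd_t(\theta)$, and $C^*=S\cup(F\cap A)$.
By induction, $C^*$ is among the sets~\eqref{eq:cand}, and it passes the treewidth test.
Let $C$ be the selected set of the same type.
By Observation~\ref{obs}(i), there is no edge between $A$ and $F\setminus(A\cup S)$.
Hence $G[F]$ and $G[C\cup(F\setminus A)]$ arise by gluing $G[C^*]$ and $G[C]$, respectively, to the same graph, namely $G[F\setminus A]$ without the edges inside $S$.
So $C\cup(F\setminus A)$ is feasible.
It cannot be better than $F$, and thus $C=C^*$.

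At the root, every listed set induces a graph of treewidth less than $rk$.
We test each for feasibility and return the best feasible one, if there is any.
\end{proof}

\subsection{Treewidth linear in the clique number}

\begin{proof}[Proof of Corollary~\ref{cor:twins}]
By Theorem~\ref{thm:graphs}, it suffices to show that $\atin(G)\le c$ for every $G\in\mathcal{G}$.
Let $x\in\STAB(G)$, and let $M$ be a positive integer.
Replace each vertex $v$ by a clique $Q_v$ of $\lfloor Mx(v)\rfloor+1$ true twins.
The resulting graph $G'$ belongs to $\mathcal{G}$.
Every clique of $G$ has $x$-weight at most $1$, so $\omega(G')\le M+n$.
Thus $G'$ has a tree decomposition $(T,\{X'_t\})$ with bags of size at most $c(M+n)+1$.

Put $X_t=\{v:Q_v\subseteq X'_t\}$.
Every clique of $G'$ lies in a bag, and a nonempty intersection of subtrees is a subtree.
So $(T,\{X_t\})$ is a tree decomposition of $G$.
It satisfies $x(X_t)\le|X'_t|/M\le c+(cn+1)/M$ for all $t$.
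Letting $M$ tend to infinity completes the proof.
\end{proof}

\begin{remark}\label{rem:example}
Marx~\cite{MarxTT} constructed hypergraphs $H$ of bounded adaptive width and unbounded fractional hypertree width.
Their vertices are the nodes of a complete binary tree.
Their edges are the root-to-leaf paths, together with two-element edges that form a graph of maximum degree at most a constant $\Delta$.
Let $G$ be the primal graph of such an $H$.
If a largest antichain of the tree order inside a set $X$ has size $q$, then $X$ is covered by $q$ root-to-leaf paths and contains an independent set of size at least $q/(\Delta+1)$.
So $\tin(G)\ge\fhw(H)/(\Delta+1)$.

Now let $G'$ be a non-null graph obtained from $G$ by replacing each vertex $v$ by $m(v)\ge0$ true twins.
Then $m/\omega(G')\in\FI(H)$, and therefore $\tw(G')<\adw(H)\cdot\omega(G')$.
These graphs form a hereditary class that satisfies the hypothesis of Corollary~\ref{cor:twins} and has unbounded tree-independence number.
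The class excludes a complete bipartite graph as an induced subgraph, so by~\cite{ABCMMRW} its induced matching treewidth is unbounded too.
\end{remark}

\end{document}
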